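\documentclass[12pt,a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage{times}
\usepackage{a4wide}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\proof}{\noindent{\it Proof: }}
\newcommand{\proofbox}{\hfill\mbox{ $\Box$}\par\medskip}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Mz}{\mathcal{M}_z}
\newcommand{\Hde}{\mathcal{H}^{d-1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}

\title{The Lebesgue constants of Fourier sums over a convex body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $K$ be a convex body in $\R^d$, $d\ge2$, and let $L(RK)$ be the Lebesgue
constant of the partial sums of multiple Fourier series with frequencies in
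$RK$. We determine $L(RK)$ up to an error $o(R^{(d-1)/2})$, without any
assumption on the boundary of $K$. For the unit ball, it follows that
$R^{-(d-1)/2}L(RK)$ converges, and the limit is found explicitly. For an
analytic body of positive curvature, the limit exists if and only if $K$ has no
center of symmetry other than the origin. For an arbitrary body, $L(RK)$ has
the order $R^{(d-1)/2}$ precisely if the affine surface area of $K$ is
positive. The main tool is a stationary phase formula in the mean for phases
which are merely convex.
\end{abstract}

\section{Introduction}

Let $K$ be a convex body in $\R^d$, that is, a compact convex set with interior
points. A natural way to sum a Fourier series on the torus $\R^d/\Z^d$ is to
keep the frequencies in the dilate $RK$ and to let $R$ tend to infinity. The
norm of this partial sum operator on the space of continuous functions is the
Lebesgue constant $L(RK)$. It is the $L^1$ norm of the corresponding Dirichlet
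kernel, and it is the basic quantity in questions of uniform convergence. For
$d=1$, Fej\'er \cite{Fej10} proved that
$L(R[-1,1])=\frac4{\pi^2}\log R+O(1)$. In higher dimensions, the growth depends
on the shape of $K$. For polytopes the order is $(\log R)^d$ (Belinsky
\cite{Bel77}), and asymptotic formulae are available for several classes of
them. For the Euclidean unit ball $B^d$, the work of Il'in \cite{Ili68},
Babenko \cite{Bab71} and Shapiro \cite{Sha75} shows that
\begin{equation}\label{classical}
c_1R^{\frac{d-1}2}\le L(RB^d)\le c_2R^{\frac{d-1}2}
\end{equation}
for $R\ge1$, with positive constants depending on $d$. Yudin \cite{Yud75}
extended the upper bound to a class of sets which includes all convex bodies.
Lower bounds of the same order were obtained under smoothness and curvature
assumptions, see Carenini and Soardi \cite{CS83}, whereas Podkorytov
\cite{Pod87} showed that intermediate rates occur for planar convex bodies. We
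refer to the survey by Liflyand \cite{Lif06} and to the book by Trigub and
Belinsky \cite{TB04} for a full account.

In contrast to the case of an interval, (\ref{classical}) gives only the order
of growth. Whether $R^{-(d-1)/2}L(RB^d)$ has a limit has, as far as we know,
remained open since (\ref{classical}) was found, even for the disc. The
difficulty is visible in the Poisson summation formula, which represents the
Dirichlet kernel by an oscillating series. This series does not converge
absolutely, and all of its terms contribute to the leading order.

The aim of this article is to settle this question, and to find the leading
term of $L(RK)$ for every convex body $K$. For the ball, the limit exists and is
the integrated first moment of an explicit random series. For a ball whose
center is not the origin, it does not exist. In general, $R^{-(d-1)/2}L(RK)$ is
asymptotically equal to a bounded function of $R$ which is defined in terms of
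the support function and the generalized curvature of $K$. This function either
vanishes identically or stays away from zero, and thus we also obtain a
characterization of the convex bodies for which Yudin's bound is sharp.

Let us indicate the relation to earlier work on the Fourier transform of a
convex body. Its asymptotic behavior was found by Hlawka \cite{Hla50} and Herz
\cite{Her62} for sufficiently smooth bodies of positive curvature. For
arbitrary convex bodies, the sharp order of decay in the quadratic mean is due
to Brandolini, Hofmann and Iosevich \cite{BHI03}. We show that the terms of
Hlawka and Herz describe the Dirichlet kernel of every convex body in the mean.
Random series similar to ours are known from the distribution of the error term
in lattice point problems, see Heath-Brown \cite{HB92} and Bleher \cite{Ble92}.
There the randomness is produced by averaging over $R$. Here it comes from the
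integration over the torus, and the results hold along all values of $R$.

\section{The Dirichlet kernel and the main results}\label{Sec:2}

We work in $\R^d$, $d\ge2$, with scalar product $\ip{\cdot}{\cdot}$, norm
$\|\cdot\|$, origin $o$ and unit sphere $S^{d-1}$, and we abbreviate $m:=d-1$.
The Lebesgue measure of a set $A$ is $|A|$, and $\Hde$ is the
$(d-1)$-dimensional Hausdorff measure. Our reference for convexity is Schneider
\cite{Sch14}. With $e(t):=e^{2\pi it}$ and $Q:=[-\frac12,\frac12]^d$, the
Dirichlet kernel and the Lebesgue constant are
$$
D_R(x):=\sum_{n\in RK\cap\Z^d}e(\ip nx),\qquad L(RK):=\int_Q|D_R(x)|\,dx .
$$
Throughout, $\theta_k$ and $\theta_k'$, $k\in\Z^d$, are independent random
variables, uniformly distributed in $[0,1]$, and $\E$ denotes expectation. We
start with the spherical partial sums.

\begin{theo}\label{ball}
For every $d\ge2$,
$$
\lim_{R\to\infty}R^{-\frac{d-1}2}L(RB^d)=\frac1\pi\int_Q\E\,\bigg|\sum_{k\in\Z^d}
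\frac{\cos(2\pi\theta_k)}{\|x+k\|^{(d+1)/2}}\bigg|\,dx .
$$
\end{theo}

To treat a general convex body $K$, we need some notation. A convex function is
called twice differentiable at a point if it has a second order Taylor
expansion there. By Alexandrov's theorem, this is the case almost everywhere.
Let $h$ be the support function of $K$. If $h$ is twice differentiable at
$u\in S^{d-1}$, then $\nabla h(u)$ is the boundary point of $K$ with exterior
normal $u$, and we write $F(u)$ for the determinant of the Hessian of $h$ at
$u$, restricted to $u^\perp$. At all other points we put $F(u):=0$. The
curvature function $F$ is the density of the absolutely continuous part of the
surface area measure of $K$, hence its integral is at most the surface area
$S(K)$. Moreover, if $\kappa$ is the generalized Gauss curvature, then the
affine surface area of $K$ is
\begin{equation}\label{asa}
\int_{\partial K}\kappa^{\frac1{d+1}}\,d\Hde=\int_{S^{d-1}}F^{\frac d{d+1}}\,d\Hde ;
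\end{equation}
see Hug \cite{Hug96}. For $\xi\in\R^d\setminus\{o\}$, let
$$
\alpha(\xi):=\frac1{2\pi}\,\|\xi\|^{-\frac{d+1}2}F(\xi/\|\xi\|)^{\frac12}.
$$
We use the index sets $I:=\Z^d\times\{-1,1\}$ and
$I_M:=\{(k,\sigma)\in I:\|k\|_\infty\le M\}$, $M\in\N_0$. To
$\nu=(k,\sigma)\in I$ we assign a phase, an amplitude and a boundary point of
$K$, namely
\begin{align*}
\varphi_\nu(x)&:=\sigma\,h(\sigma(x+k)),\\
a_\nu(x)&:=e\big(-\sigma\tfrac{d+1}8\big)\,\alpha(\sigma(x+k)),\\
p_\nu(x)&:=\nabla\varphi_\nu(x)=(\nabla h)(\sigma(x+k)),
\end{align*}
the last of which is defined for almost all $x$. We write
$\Mz\,g(z):=\lim_{T\to\infty}(2T)^{-d}\int_{[-T,T]^d}g(z)\,dz$ for the mean
value of an almost periodic function $g$ on $\R^d$, and we define
\begin{equation}\label{LambdaM}
\Lambda_M(R):=\int_Q\Mz\,\bigg|\sum_{\nu\in I_M}a_\nu(x)\,
e\big(R\varphi_\nu(x)+\ip{p_\nu(x)}z\big)\bigg|\,dx .
\end{equation}

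\begin{theo}\label{main}
Let $K$ be a convex body in $\R^d$. As $M\to\infty$, the functions $\Lambda_M$
converge uniformly on $\R$ to a bounded continuous function $\Lambda_K$, and
$$
L(RK)=\big(\Lambda_K(R)+o(1)\big)\,R^{\frac{d-1}2}\qquad\text{as }R\to\infty .
$$
\end{theo}

\begin{coro}\label{order}
Let $K$ be a convex body in $\R^d$. Then
$$
\liminf_{R\to\infty}R^{-\frac{d-1}2}L(RK)\ge
\frac{2^{-(d-1)/2}}{\pi(d-1)}\int_{S^{d-1}}F^{\frac12}\,d\Hde .
$$
If the affine surface area of $K$ is positive, then $L(RK)$ is of exact order
$R^{(d-1)/2}$, and otherwise $L(RK)=o(R^{(d-1)/2})$. In either case,
$\frac1T\int_1^TR^{-(d-1)/2}L(RK)\,dR$ converges as $T\to\infty$.
\end{coro}

The function $\Lambda_K$ can depend on $R$ only through linear relations with
integer coefficients among the points $p_\nu(x)$. These relations can be listed
if $K$ is analytic. By this we mean that $h$ is real analytic on
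$\R^d\setminus\{o\}$ and $F>0$, or equivalently, that $\partial K$ is an
analytic hypersurface of positive Gauss curvature.

\begin{theo}\label{analytic}
Let $K$ be an analytic convex body in $\R^d$.
\begin{enumerate}
\item[{\rm(a)}] If $K$ has no center of symmetry, then
\begin{equation}\label{steinhaus}
\lim_{R\to\infty}R^{-\frac{d-1}2}L(RK)=\int_Q\E\,\bigg|\sum_{k\in\Z^d}
\big(\alpha(x+k)e(\theta_k)+\alpha(-x-k)e(\theta_k')\big)\bigg|\,dx .
\end{equation}
\item[{\rm(b)}] If $K$ is symmetric about $y_0$, then
$R^{-(d-1)/2}L(RK)=\Psi(Ry_0)+o(1)$, where
$$
\Psi(v):=2\int_Q\E\,\bigg|\sum_{k\in\Z^d}\alpha(x+k)\,e(\ip vk)
\cos(2\pi\theta_k)\bigg|\,dx .
$$
The limit as $R\to\infty$ exists if and only if $y_0=o$.
\end{enumerate}
\end{theo}

For almost all $x$, the random series in these statements converge almost
surely and in the quadratic mean; see (\ref{tail}). Theorem \ref{ball} is the
case $F\equiv1$, $y_0=o$ of part (b). Our method gives no rate of convergence.
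For bodies which are not analytic, Theorem \ref{main} reduces the existence of
the limit to a property of $\Lambda_K$, but we do not classify the bodies that
have this property.

\section{Approximation of the kernel by finitely many waves}\label{Sec:3}

All results of Section \ref{Sec:2} are derived from a description of the
Dirichlet kernel itself. We put
$$
S_{M,R}(x):=\sum_{\nu\in I_M}a_\nu(x)\,e(R\varphi_\nu(x)).
$$
For a smooth body of positive curvature, the two terms which belong to a given
$k$ form the principal part of the Fourier transform of $RK$ at $x+k$, divided
by $R^{m/2}$.

\begin{theo}\label{waves}
For every convex body $K$ in $\R^d$,
$$
\lim_{M\to\infty}\ \limsup_{R\to\infty}\int_Q
\Big|R^{-\frac{d-1}2}D_R(x)-S_{M,R}(x)\Big|\,dx=0 .
$$
\end{theo}

We outline the proof, which is carried out in Section \ref{Sec:4}. The
normalized kernels are uniformly integrable (Lemma \ref{yudin}), and therefore
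a thin slab around the hyperplane $x_d=0$ can be ignored. Outside this slab we
sum over the last coordinate of $n$. This leaves two exponential sums in $m$
variables, associated with the upper and the lower boundary of $K$. In these
sums, any set of terms of small density may be changed, by Parseval's identity.
It is for this reason that information on almost all boundary points suffices.

The phases of the two sums involve the integer part function. Facets with a
rational normal direction contribute only a power of $\log R$. On the rest of
the boundary the fractional parts are equidistributed (Lemma \ref{equi}), so
that the integer part can be removed by a finite Fourier expansion. After
smoothing, Poisson summation leads to finitely many oscillatory integrals with a
convex phase. These are evaluated in Lemma \ref{phase}, the proof of which is
postponed to Section \ref{Sec:6}. Finally, the cutoffs introduced on the way are
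removed with the help of Lemma \ref{average}, which implies that the waves
$a_\nu e(R\varphi_\nu)$ are asymptotically orthogonal.

\section{Proof of Theorem \ref{waves}}\label{Sec:4}

We first collect some properties of the waves. Polar coordinates show that
$a_\nu\in L^1(Q)$, since $\frac{d+1}2<d$, that $a_\nu$ is square integrable on
$Q$ outside any neighborhood of $o$, and that
\begin{equation}\label{tail}
\sum_{\nu\notin I_M}\int_Q|a_\nu|^2\,dx
\le2\int_{\|\xi\|\ge M+\frac12}\alpha(\xi)^2\,d\xi\le\frac{S(K)}{\pi^2(2M+1)},
\qquad M\in\N_0 .
\end{equation}

\begin{lemma}\label{distinct}
For almost all $x$, the points $p_\nu(x)$ with $a_\nu(x)\ne0$ are pairwise
distinct.
\end{lemma}

\proof Let $u\in S^{d-1}$ and $F(u)>0$. If $u'\ne u$ were another exterior unit
normal at $\nabla h(u)$, then $u'\ne-u$, and $h$ would be linear on the segment
from $u$ to $u'$. This would imply $F(u)=0$. Hence, if $a_\nu(x)\ne0$ and
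$p_\nu(x)=p_{\nu'}(x)$, where $\nu=(k,\sigma)$ and $\nu'=(k',\sigma')$, then
$\sigma'(x+k')$ is a positive multiple of $\sigma(x+k)$. For $k=k'$ this forces
$\nu=\nu'$, and for $k\ne k'$ it confines $x$ to a line. \proofbox

\begin{lemma}\label{average}
Let $q\in\{1,2\}$, let $J\subset I$ be finite, and let $b_\nu\in L^q(\R^d)$ for
$\nu\in J$. Then, as $R\to\infty$,
$$
\int_{\R^d}\bigg|\sum_{\nu\in J}b_\nu\,e(R\varphi_\nu)\bigg|^qdx
=\int_{\R^d}\Mz\,\bigg|\sum_{\nu\in J}b_\nu\,
e\big(R\varphi_\nu+\ip{p_\nu}z\big)\bigg|^qdx+o(1).
$$
\end{lemma}

\proof Fix $z\in\R^d$ and replace $x$ by $x+z/R$ on the left-hand side. We have
$b_\nu(\cdot+z/R)\to b_\nu$ in $L^q$, and
$R(\varphi_\nu(x+z/R)-\varphi_\nu(x))\to\ip{p_\nu(x)}z$ for almost all $x$. By
dominated convergence, the assertion holds without $\Mz$ for each fixed $z$.
The error is bounded independently of $z$ and $R$. Hence the assertion also
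holds with the average over $[-T,T]^d$ in place of $\Mz$, for each fixed $T$.

For fixed $x$, the function $\Phi(\vartheta):=|\sum_\nu b_\nu(x)e(\vartheta_\nu)|^q$
is continuous on the torus $(\R/\Z)^J$. As $T\to\infty$, the average of
$\Phi((\vartheta_\nu+\ip{p_\nu(x)}z)_\nu)$ over $z\in[-T,T]^d$ converges
uniformly in $\vartheta$. Indeed, this is clear if $\Phi$ is a character, and
it follows in general by uniform approximation. Since
$\Phi\le(\sum_\nu|b_\nu(x)|)^q$, the error made in passing from the average to
$\Mz$ tends to zero in $L^1(dx)$ as $T\to\infty$, uniformly in $R$. \proofbox

If $b_\nu\in L^2(\R^d)$ vanishes wherever $a_\nu$ does, then the two lemmas
give
\begin{equation}\label{orth}
\lim_{R\to\infty}\int_{\R^d}\bigg|\sum_{\nu\in J}b_\nu\,e(R\varphi_\nu)\bigg|^2dx
=\sum_{\nu\in J}\int_{\R^d}|b_\nu|^2\,dx .
\end{equation}
The proof of the next lemma follows the argument for the upper bound in Yudin
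\cite{Yud75}.

\begin{lemma}\label{yudin}
The functions $R^{-m/2}D_R$, $R\ge1$, are uniformly integrable on $Q$.
\end{lemma}

\proof Let $C$ denote constants depending only on $K$. At most $CR^m$ lattice
lines parallel to a coordinate axis meet $RK$, and each of them does so in a
segment. Hence Parseval's identity yields, for $l\in\N$ and $j=1,\ldots,d$,
$$
\int_Q|e(lx_j)-1|^2\,|D_R(x)|^2\,dx\le C\,l\,R^m .
$$
For $s\in\N$, let $A_s:=\{x:2^{-s-1}<\|x\|_\infty\le2^{-s}\}$ and $l:=2^{s-1}$.
If $x\in A_s$, then $|e(lx_j)-1|\ge\sqrt2$ for some $j$. Thus
$\int_{A_s}|D_R|^2\le C2^sR^m$, and for measurable $E\subset Q$ we get
$$
R^{-m/2}\int_E|D_R|\,dx\le C\sum_{s\ge1}2^{s/2}\min\{|E|,2^{-sd}\}^{1/2}.
$$
Since $d\ge2$, the right-hand side tends to zero with $|E|$. \proofbox

From now on we write $x=(x',t)$ with $x'\in\R^m$, and similarly $k=(k',k_d)$
and $p_\nu=(p_\nu',p_{\nu,d})$. Let $\Pi$ be the interior of the orthogonal
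projection of $K$ to $\R^m$. On its closure $\overline\Pi$ we consider the
concave function $f(y):=\max\{s:(y,s)\in K\}$. For $0<|t|\le\frac12$, we put
$$
\beta_t(s):=\frac{e(t(\lfloor s\rfloor+1))}{e(t)-1},\qquad
U^K_R(x):=\sum_{n\in R\overline\Pi\cap\Z^m}e(\ip n{x'})\,\beta_t(Rf(n/R)).
$$
For real numbers $r\le s$, the sum of $e(jt)$ over the integers $j\in[r,s]$ is
$\beta_t(s)+\beta_{-t}(-r)$. Therefore
\begin{equation}\label{split}
D_R(x)=U_R^K(x)+U_R^{-K}(-x).
\end{equation}
Let $S^K_{M,R}(x)$ be the part of $S_{M,R}(x)$ which consists of the terms with
$\sigma(t+k_d)>0$. Replacing $(K,x,k)$ by $(-K,-x,-k)$ preserves $a_\nu$ and
$\varphi_\nu$ and reverses this inequality, hence
\begin{equation}\label{splitS}
S_{M,R}(x)=S^K_{M,R}(x)+S^{-K}_{M,R}(-x).
\end{equation}

Let $\Pi_\Q$ be the set of points of $\Pi$ at which $f$ is differentiable with
$\nabla f\in\Q^m$.

\begin{lemma}\label{equi}
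Let $\psi:\R^m\to[0,1]$ be continuous with compact support in $\Pi$, and let
$\omega:\R\to[0,\infty)$ be continuous and $1$-periodic. Then
$$
\limsup_{R\to\infty}R^{-m}\sum_{n\in\Z^m}\psi(n/R)\,\omega(Rf(n/R))
\le|\Pi|\int_0^1\omega(s)\,ds+|\Pi_\Q\cap{\rm supp}\,\psi|\,\max\omega .
$$
\end{lemma}

\proof Fix $T\in\N$. For $v\in\{0,\ldots,T-1\}^m$ and $y\in\R^m$, put
$y_v:=(\lfloor Ry\rfloor+v)/R$, with integer parts taken coordinatewise. For
each $v$, the normalized sum equals $\int\psi(y_v)\,\omega(Rf(y_v))\,dy$. As
$R\to\infty$, we have $\psi(y_v)\to\psi(y)$, and
$R(f(y_v)-f(y_o))\to\ip{\nabla f(y)}v$ whenever $f$ is differentiable at $y$.
We average over $v$ and apply Fatou's lemma to see that the upper limit is at
most
$$
\int_\Pi\psi(y)\,\sup_{c\in\R}\ T^{-m}\sum_v\omega\big(c+\ip{\nabla f(y)}v\big)\,dy .
$$
If $\nabla f(y)\notin\Q^m$, then the supremum tends to $\int_0^1\omega$ as
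$T\to\infty$, by Weyl's equidistribution theorem. It never exceeds
$\max\omega$. \proofbox

To state the stationary phase formula, let
$$
H(\eta):=h((\eta,1))=\max_{y\in\overline\Pi}\big(\ip\eta y+f(y)\big),\qquad\eta\in\R^m .
$$
Let $\Delta(\eta)$ be the determinant of the Hessian of $H$ at $\eta$, and zero
if there is no Hessian. At $\zeta=(\eta,1)$, the Hessian of $h$ annihilates
$\zeta$, and the product of its other eigenvalues is
$\|\zeta\|^{-m}F(\zeta/\|\zeta\|)$. Its cofactor at the last diagonal entry is
this product times $\|\zeta\|^{-2}$. Thus
$\Delta(\eta)=4\pi^2\alpha((\eta,1))^2$. If $\nu=(k,\sigma)$, $\tau:=t+k_d$,
$\sigma\tau>0$ and $\eta:=(x'+k')/\tau$, then homogeneity gives
\begin{equation}\label{chart}
\varphi_\nu(x)=\tau H(\eta),\qquad p_\nu'(x)=\nabla H(\eta),\qquad
a_\nu(x)=\frac{e(-\sigma m/8)}{2\pi i\tau}\,|\tau|^{-m/2}\Delta(\eta)^{1/2}.
\end{equation}
Let $\Pi_+$ be the set of points of $\Pi$ at which $f$ is twice differentiable
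with an invertible Hessian. For $\psi\in L^2(\Pi)$ and $\lambda>0$, we define
\begin{align*}
T_\lambda\psi(\eta)&:=\lambda^{m/2}\int_\Pi\psi(y)\,e\big(\lambda(\ip\eta y+f(y))\big)\,dy,\\
V_\lambda\psi(\eta)&:=e(-m/8)\,\psi(\nabla H(\eta))\,\Delta(\eta)^{1/2}\,e(\lambda H(\eta)).
\end{align*}
Here and below, a product containing the factor $\Delta(\eta)$ is zero where
$\Delta(\eta)=0$. By Plancherel's theorem, $T_\lambda$ is an isometry from
$L^2(\Pi)$ into $L^2(\R^m)$.

\begin{lemma}\label{phase}
For every Borel function $g\ge0$ on $\R^m$,
\begin{equation}\label{transform}
\int_{\R^m}g(\nabla H(\eta))\,\Delta(\eta)\,d\eta=\int_{\Pi_+}g(y)\,dy .
\end{equation}
If $\psi\in L^2(\Pi)$ and $B\subset\R^m$ is bounded and measurable, then
$T_\lambda\psi-V_\lambda\psi\to0$ in $L^1(B)$ as $\lambda\to\infty$.
\end{lemma}

This lemma is proved in Section \ref{Sec:6}. For $0<\delta<\frac12$, let
$Q_\delta:=\{x\in Q:|t|\ge\delta\}$.

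\begin{lemma}\label{upper}
For each $\delta\in(0,\frac12)$,
$$
\lim_{M\to\infty}\ \limsup_{R\to\infty}\int_{Q_\delta}
\big|R^{-m/2}U^K_R-S^K_{M,R}\big|\,dx=0 .
$$
\end{lemma}

\proof Let $\varepsilon\in(0,\frac14)$. In this proof, the constants implied by
$\ll$ depend only on $K$ and $\delta$. We write $A_R\approx B_R$ if the upper
limit of $\int_{Q_\delta}|A_R-B_R|$, as $R\to\infty$, is $\ll\sqrt\varepsilon$.
Note that $|\beta_t|\ll1$ for $\delta\le|t|\le\frac12$, and that
\begin{equation}\label{parseval}
\int_{Q_\delta}\bigg|R^{-m/2}\sum_{n\in\Z^m}c_n(t)\,e(\ip n{x'})\bigg|\,dx
\le\sup_{\delta\le|t|\le1/2}\bigg(R^{-m}\sum_{n\in\Z^m}|c_n(t)|^2\bigg)^{1/2}.
\end{equation}

\medskip\noindent{\it Step 1: rational facets.}
For $p\in\Q^m$, the set of points of $\Pi$ at which $f(y)-\ip py$ attains its
maximum is convex, and $f$ is affine on it. These countably many sets cover
$\Pi_\Q$, and their boundaries are null sets. Hence there is a union $P$ of
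finitely many disjoint closed boxes with edges parallel to the axes, each lying
in the interior of one of these sets, such that
$|\Pi_\Q\setminus P|<\varepsilon$. Clearly $P\cap\Pi_+=\emptyset$.

Consider one of the boxes, with slope $p$, and let $l\in\N$ satisfy
$lp\in\Z^m$. We have $\beta_t(s+j)=e(tj)\beta_t(s)$ for $j\in\Z$. Therefore the
terms of $U_R^K$ for which $n/R$ lies in the box and $n$ lies in a fixed class
modulo $l\Z^m$ add up to a factor of modulus $\ll1$ times
$\sum_ve(l\ip v{x'+tp})$, where $v$ runs through the lattice points of a box of
size $O(R)$. This is a product of $m$ geometric sums, and its $L^1$ norm with
respect to $x'$ is $O((\log R)^m)$, uniformly in $t$. So $P$ contributes
$o(R^{m/2})$ to $U_R^K$ in $L^1(Q_\delta)$.

Choose a smooth function $\psi:\R^m\to[0,1]$ with compact support in
$\Pi\setminus P$ such that $\int_{\Pi\setminus P}(1-\psi)^2<\varepsilon$. The
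set $\overline\Pi\setminus P$ is Jordan measurable, and thus (\ref{parseval})
yields
$$
R^{-m/2}U_R^K\approx R^{-m/2}\sum_n\psi(n/R)\,\beta_t(Rf(n/R))\,e(\ip n{x'}).
$$

\medskip\noindent{\it Step 2: removal of the integer part.}
The function $s\mapsto e(-ts)\beta_t(s)$ is $1$-periodic, and its $j$th Fourier
coefficient is $(2\pi i(t+j))^{-1}$. On $(0,1)$, this function and its
derivative are $\ll1$. Hence the weighted Fej\'er means
$$
\beta_{t,N}(s):=\sum_{|j|<N}\Big(1-\frac{|j|}N\Big)\frac{e((t+j)s)}{2\pi i(t+j)}
$$
are $\ll1$, and they converge to $\beta_t(s)$ uniformly in $t$ and in those $s$
whose distance from $\Z$ is at least $\varepsilon$. Consequently, there is a
continuous $1$-periodic function $\omega$ with $\max\omega\ll1$ and
$\int_0^1\omega\ll\varepsilon$ such that $|\beta_t-\beta_{t,N}|^2\le\omega$ for
all $t$ under consideration and all sufficiently large $N$. For such $N$,
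Lemma \ref{equi} and (\ref{parseval}) show that
$$
R^{-m/2}U_R^K\approx\sum_{|j|<N}\frac{1-|j|/N}{2\pi i(t+j)}\;
R^{-m/2}\sum_nu_{t+j}(n)\,e(\ip n{x'}),
$$
where $u_\tau(y):=\psi(y/R)\,e(\tau Rf(y/R))$.

\medskip\noindent{\it Step 3: Poisson summation.}
We write $\widehat u(\xi):=\int u(y)e(\ip\xi y)\,dy$. Fix a smooth function
$\chi:\R^m\to[0,1]$ with compact support and $\chi(o)=1$. For $N'\in\N$, let
$\rho$ be the Schwartz function with $\widehat\rho(\xi)=\chi(\xi/N')$. Then
$\int\rho=1$ and $\int|\rho(z)|\,\|z\|\,dz=O(1/N')$.

Since $f$ is locally Lipschitz on $\Pi$, the functions $u_\tau$ with
$|\tau|\le N$ and $R\ge1$ have a Lipschitz constant depending only on $K$,
$\psi$ and $N$. Moreover, the support of $u_\tau-u_\tau(\cdot-z)$ contains
$\ll R^m$ lattice points, for every $z$. By Minkowski's inequality,
$$
\bigg(R^{-m}\sum_n|u_\tau(n)-(u_\tau*\rho)(n)|^2\bigg)^{1/2}\le\frac{C(K,\psi,N)}{N'} .
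$$
If $N'$ is sufficiently large, we may therefore replace $u_\tau$ by the Schwartz
function $u_\tau*\rho$. The Poisson summation formula then gives
\begin{equation}\label{poisson}
R^{-m/2}U_R^K\approx\sum_{|k_d|<N}\ \sum_{k'\in\Z^m}
\frac{1-|k_d|/N}{2\pi i(t+k_d)}\ \chi\Big(\frac{x'+k'}{N'}\Big)\,
R^{-m/2}\,\widehat{u_{t+k_d}}(x'+k'),
\end{equation}
and only finitely many terms do not vanish on $Q$.

\medskip\noindent{\it Step 4: stationary phase.}
For $\tau>0$, we have
$R^{-m/2}\widehat{u_\tau}(\xi)=\tau^{-m/2}\,T_{R\tau}\psi(\xi/\tau)$. For
$\tau<0$, we get the complex conjugate of
$|\tau|^{-m/2}\,T_{R|\tau|}\psi(\xi/\tau)$. For each fixed $t$, Lemma
\ref{phase} allows us to replace $T$ by $V$ in (\ref{poisson}), with an error
that tends to zero in $L^1(dx')$. These errors are bounded uniformly in $t$ and
$R$, because both operators have norm at most one on $L^2$. So the error tends
to zero in $L^1(Q_\delta)$. In view of (\ref{chart}), we arrive at
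\begin{equation}\label{weighted}
R^{-m/2}U^K_R\approx\sum_{\nu\in I}{\bf1}_\nu\,c_\nu\,a_\nu\,e(R\varphi_\nu),
\end{equation}
where ${\bf1}_\nu(x)$ is the indicator function of $\sigma(t+k_d)>0$ and
$$
c_\nu(x):=\max\Big\{1-\frac{|k_d|}N,\,0\Big\}\;\chi\Big(\frac{x'+k'}{N'}\Big)\,
\psi(p'_\nu(x))\in[0,1].
$$

\medskip\noindent{\it Step 5: removal of the weights.}
We sum over $k'$, integrate over $x'$ and use (\ref{chart}) and
(\ref{transform}). Since $\Pi_+\subset\Pi\setminus P$, this gives
$$
\sum_{\nu\in I}\int_{Q_\delta}{\bf1}_\nu\,(1-\psi(p_\nu'))^2|a_\nu|^2\,dx
=\sum_{j\in\Z}\int_{\delta\le|t|\le\frac12}\frac{dt}{4\pi^2(t+j)^2}
\int_{\Pi_+}(1-\psi)^2\,dy\ll\varepsilon .
$$
As $N,N'\to\infty$, we have $c_\nu\to\psi(p_\nu')$, and
$\sum_\nu|a_\nu|^2$ is integrable on $Q_\delta$. So we may assume that $N$ and
$N'$ were chosen so large that
$$
\sum_{\nu\in I}\int_{Q_\delta}{\bf1}_\nu\,(1-c_\nu)^2|a_\nu|^2\,dx\ll\varepsilon .
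$$
For all sufficiently large $M$, the weights $c_\nu$ with $\nu\notin I_M$ vanish
on $Q$. Then (\ref{orth}) and (\ref{weighted}) imply that
$R^{-m/2}U_R^K\approx S^K_{M,R}$. Since $\varepsilon$ was arbitrary, the lemma
follows. \proofbox

\noindent{\it Proof of Theorem \ref{waves}: }
By (\ref{split}), (\ref{splitS}) and Lemma \ref{upper}, applied to $K$ and to
$-K$, the assertion holds with $Q_\delta$ in place of $Q$. Let
$E:=Q\setminus Q_\delta$, so that $|E|=2\delta$. By Lemma \ref{yudin},
$R^{-m/2}\int_E|D_R|$ tends to zero with $\delta$, uniformly in $R\ge1$.
Moreover, (\ref{tail}) and (\ref{orth}) yield
$$
\limsup_{R\to\infty}\int_E|S_{M,R}|\,dx\le2\int_E\alpha(x)\,dx
+\frac{(2\delta S(K))^{1/2}}\pi ,
$$
which tends to zero with $\delta$, uniformly in $M$. \proofbox

\section{Integer relations and the proofs of the main results}\label{Sec:5}

\noindent{\it Proof of Theorem \ref{main}: }
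By Lemma \ref{distinct}, for almost all $x$ the sum in (\ref{LambdaM}) is a
trigonometric polynomial in $z$ whose nonzero terms have distinct frequencies.
The mean value of the square of its modulus is the sum of the $|a_\nu(x)|^2$,
and the same is true for any part of the sum. Hence the Cauchy--Schwarz
inequality and (\ref{tail}) give
$$
|\Lambda_{M'}(R)-\Lambda_M(R)|\le\frac1\pi\Big(\frac{S(K)}{2M+1}\Big)^{1/2}
\qquad\text{for }M'\ge M\text{ and }R\in\R .
$$
Each $\Lambda_M$ is bounded and continuous, by dominated convergence. Thus the
uniform limit $\Lambda_K$ exists and has the same properties. Lemma
\ref{average}, with $q=1$ and with $b_\nu$ equal to $a_\nu$ on $Q$ and zero
elsewhere, shows that $\int_Q|S_{M,R}|=\Lambda_M(R)+o(1)$ for fixed $M$. The
assertion now follows from Theorem \ref{waves}. \proofbox

\noindent{\it Proof of Corollary \ref{order}: }
The mean value of the modulus of a trigonometric polynomial is at least the
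modulus of any of its coefficients. Taking $\nu=(o,1)$, we get
$$
\Lambda_K(R)\ge\int_{\|x\|\le\frac12}\alpha(x)\,dx
=\frac{2^{-m/2}}{\pi m}\int_{S^{d-1}}F^{\frac12}\,d\Hde
$$
for all $R$. By (\ref{asa}), this is positive if the affine surface area is
positive. Otherwise $F=0$ almost everywhere, and $\Lambda_K\equiv0$.

For fixed $x$, the mean value in (\ref{LambdaM}) is a continuous function of
the point $(R\varphi_\nu(x))_{\nu\in I_M}$ of a torus, so its average over
$R\in[1,T]$ converges as $T\to\infty$. By dominated convergence the same holds
for $\Lambda_M$, and by uniform convergence it holds for $\Lambda_K$.
\proofbox

For Theorem \ref{analytic} we use the theorem of Kronecker and Weyl: if
$q_1,\ldots,q_N\in\R^d$ are linearly independent over $\Z$ and $\Phi$ is
continuous on $(\R/\Z)^N$, then
\begin{equation}\label{kronecker}
\Mz\,\Phi\big(\vartheta_1+\ip{q_1}z,\ldots,\vartheta_N+\ip{q_N}z\big)
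=\int_{[0,1]^N}\Phi(s)\,ds
\end{equation}
for all $\vartheta_1,\ldots,\vartheta_N\in\R$. (It suffices to check this for
characters.)

\begin{lemma}\label{relations}
If $K$ is analytic, then almost all $x$ have the following property. If
$\sum_\nu l_\nu\,p_\nu(x)=o$, with integers $l_\nu$ of which only finitely many
are nonzero, then $l_{(k,1)}=l_{(k,-1)}$ for all $k$. If $K$ has no center of
symmetry, then all $l_\nu$ are zero.
\end{lemma}

\proof There are only countably many families $(l_\nu)$. For each of them,
$\sum_\nu l_\nu p_\nu$ is real analytic on the connected set
$\R^d\setminus\Z^d$. So either it vanishes only on a null set, or it vanishes
identically. Assume the latter, fix $k$, and write $l_\pm:=l_{(k,\pm1)}$. All
terms which do not belong to $k$ are continuous at $x=-k$. Hence
$l_+\nabla h(\xi)+l_-\nabla h(-\xi)$ has a limit $v$ as $\xi\to o$. Being
homogeneous of degree zero, this function is equal to $v$. Taking the scalar
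product with $\xi$, we obtain
$$
l_+h(\xi)-l_-h(-\xi)=\ip v\xi\qquad\text{for all }\xi\in\R^d .
$$
The even part of this equation reads $(l_+-l_-)(h(\xi)+h(-\xi))=0$, and thus
$l_+=l_-$. If the common value is not zero, then $h(\xi)-h(-\xi)$ is linear,
which means that $K$ has a center of symmetry. \proofbox

\noindent{\it Proof of Theorems \ref{analytic} and \ref{ball}: }
In case (a), Lemma \ref{relations} and (\ref{kronecker}) show that
$\Lambda_M(R)$ equals the right-hand side of (\ref{steinhaus}) with the sum
restricted to $\|k\|_\infty\le M$. It remains to let $M\to\infty$, using
(\ref{tail}), and to apply Theorem \ref{main}.

In case (b), the function $\alpha$ is even, and so is the support function
$h_0$ of $K-y_0$. With $q_k(x):=\nabla h_0(x+k)$, we have
$$
\varphi_{(k,\sigma)}(x)=\ip{y_0}{x+k}+\sigma h_0(x+k),\qquad
p_{(k,\sigma)}(x)=y_0+\sigma q_k(x).
$$
Hence the modulus of the sum in (\ref{LambdaM}) is
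$$
2\,\bigg|\sum_{\|k\|_\infty\le M}\alpha(x+k)\,e(\ip{Ry_0}k)\,
\cos\Big(2\pi\big(Rh_0(x+k)-\tfrac{d+1}8+\ip{q_k(x)}z\big)\Big)\bigg| .
$$
Lemma \ref{relations}, applied to $K-y_0$ and to families with $l_{(k,-1)}=0$,
shows that the vectors $q_k(x)$ are linearly independent over $\Z$ for almost
all $x$. Thus (\ref{kronecker}) and (\ref{tail}) yield
$\Lambda_K(R)=\Psi(Ry_0)$. The function $\Psi$ is continuous on $\R^d/\Z^d$, as
the partial sums converge uniformly in $v$. If $y_0=o$, the limit exists and is
$\Psi(o)$. For $K=B^d$ this proves Theorem \ref{ball}.

Now let $y_0\ne o$. The accumulation points of $Ry_0$ in $\R^d/\Z^d$, as
$R\to\infty$, form a subtorus of positive dimension. It contains $o$ and an
element $v$ of order four, and it suffices to show that $\Psi(v)>\Psi(o)$. The
character $k\mapsto e(\ip vk)$ takes exactly the values $\pm1$ and $\pm i$. For
fixed $x$, let $X$ and $Y$ be the sums of $\alpha(x+k)\cos(2\pi\theta_k)$ over
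those $k$ for which this value is real and imaginary, respectively. The random
variables $X$ and $Y$ are independent and symmetric, and neither of them
vanishes almost surely. Changing the signs of some of the cosines does not
affect their joint distribution. So the expectation in the definition of
$\Psi(v)$ is $\E\sqrt{X^2+Y^2}$. For $\Psi(o)$, the expectation is
$$
\E|X+Y|=\tfrac12\,\E\big(|X+Y|+|X-Y|\big)=\E\max\{|X|,|Y|\},
$$
which is strictly smaller. \proofbox

\noindent{\bf Remarks } \begin{enumerate}
\item The argument for part (a) shows that (\ref{steinhaus}) holds for every
convex body such that, for almost all $x$, the points $p_\nu(x)$ with
$a_\nu(x)\ne0$ are linearly independent over $\Z$.
\item The characteristic function of $\cos(2\pi\theta_k)$ is the Bessel
function $J_0$, and $\E|X|=\frac2\pi\int_0^\infty(1-\E\cos(sX))s^{-2}\,ds$.
Hence the limit in Theorem \ref{ball} can also be written as
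$$
\frac2{\pi^2}\int_Q\int_0^\infty\bigg(1-\prod_{k\in\Z^d}
J_0\Big(s\,\|x+k\|^{-\frac{d+1}2}\Big)\bigg)\frac{ds}{s^2}\,dx .
$$
\end{enumerate}

\section{Legendre duality and an oscillatory integral}\label{Sec:6}

It remains to prove Lemma \ref{phase}. The function $w:=-f$ is convex and lower
semicontinuous on $\overline\Pi$, and $H$ is its Legendre transform. Where $w$
is twice differentiable, we denote its Hessian by $A_y$. Let $\Pi_0$ be the set
of points of $\Pi$ at which $A_y$ exists and is singular. By Alexandrov's
theorem, $\Pi_0\cup\Pi_+$ has full measure in $\Pi$. We need two standard
facts; see McCann \cite{McC97} and, for the area formula, Federer \cite{Fed69}.

\begin{enumerate}
\item[(F1)] If $y\in\Pi_+$, then $H$ is twice differentiable at $\nabla w(y)$,
with gradient $y$ and Hessian $A_y^{-1}$. Every $\eta$ with $\Delta(\eta)>0$ is
of the form $\nabla w(y)$ with $y\in\Pi_+$.
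\item[(F2)] The restriction of $\nabla w$ to $\Pi_0\cup\Pi_+$ is differentiable
at each point $y$, with differential $A_y$, and so the area formula applies to
it. In particular, $\nabla w(\Pi_0)$ is a null set, and for Borel functions
$G\ge0$,
$$
\int_{\{\Delta>0\}}G(\eta)\,d\eta=\int_{\Pi_+}G(\nabla w(y))\det A_y\,dy .
$$
\end{enumerate}

Equation (\ref{transform}) is the case $G=g(\nabla H)\Delta$ of the last
formula. It shows that $V_\lambda$ is an isometry on $L^2(\Pi_+)$ and vanishes
on $L^2(\Pi_0)$. Thus Lemma \ref{phase} is a consequence of the next two
lemmas. In their proofs, functions on $\Pi$, including $w$, are extended by zero
to $\R^m$. The first proof is the usual computation of the semiclassical
measure of an oscillating function (cf.\ Zworski \cite{Zwo12}).

\begin{lemma}\label{flat}
If $\psi\in L^2(\Pi_0)$ and $B\subset\R^m$ is bounded and measurable, then
$T_\lambda\psi\to0$ in $L^1(B)$ as $\lambda\to\infty$.
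\end{lemma}

\proof Since $T_\lambda$ is an isometry, we may assume that $\psi$ vanishes
outside a compact subset $C$ of $\Pi_0$. By (F2), $\nabla w(C)$ is a compact
null set. Given $\varepsilon>0$, choose a smooth function $\chi:\R^m\to[0,1]$
which is equal to one on $\nabla w(C)$ and whose support is compact and of
measure less than $\varepsilon$. Write $\chi=\widehat\rho$ with a Schwartz
function $\rho$. A change of variables shows that
$\chi\,T_\lambda\psi=T_\lambda\psi_\lambda$, where
$$
\psi_\lambda(y):=\int\rho(z)\,\psi(y-z/\lambda)\,
e\big(\lambda(w(y)-w(y-z/\lambda))\big)\,dz ,
$$
and where $T_\lambda$ is extended to an isometry of $L^2(\R^m)$ by integrating
over $\R^m$. For fixed $z$, the factor after $\rho(z)$ converges in $L^2(dy)$
to $\psi(y)\,e(\ip{\nabla w(y)}z)$, and its norm is $\|\psi\|_2$. By
Minkowski's inequality and dominated convergence,
$\psi_\lambda\to\chi(\nabla w)\psi=\psi$ in $L^2$. Hence
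$(1-\chi)T_\lambda\psi\to0$ in $L^2$, and
$$
\limsup_{\lambda\to\infty}\int_B|T_\lambda\psi|\,d\eta
\le\limsup_{\lambda\to\infty}\int\chi\,|T_\lambda\psi|\,d\eta
\le\sqrt\varepsilon\,\|\psi\|_2 .
$$
This proves the lemma. \proofbox

On $\Pi_+$ we use a decomposition into Gaussian wave packets, in the spirit of
C\'ordoba and Fefferman \cite{CF78}. On each packet, the phase is replaced by
its osculating paraboloid. Only a weak limit has to be computed, because the
norms are known.

\begin{lemma}\label{curved}
If $\psi\in L^2(\Pi_+)$, then $T_\lambda\psi-V_\lambda\psi\to0$ in $L^2(\R^m)$
as $\lambda\to\infty$.
\end{lemma}

\proof Both operators are isometries on $L^2(\Pi_+)$. So we may assume that
$\psi$ is bounded and that $A_y$ is bounded on the set where $\psi\ne0$. The
function $\psi^*:=e(-\lambda H)V_\lambda\psi$ does not depend on $\lambda$, and
it has the same norm as $e(-\lambda H)T_\lambda\psi$. Therefore it suffices to
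prove that $e(-\lambda H)T_\lambda\psi\to\psi^*$ weakly. By (F1) and (F2), this
amounts to
\begin{equation}\label{weak}
\lim_{\lambda\to\infty}\int b\,e(-\lambda H)\,T_\lambda\psi\,d\eta
=e(-m/8)\int_{\Pi_+}\psi(y)\,b(\nabla w(y))\,(\det A_y)^{1/2}\,dy
\end{equation}
for all continuous functions $b$ on $\R^m$ with compact support.

For $y\in\Pi_+$, let $P_y$ be the second order Taylor polynomial of $w$ at $y$.
With $\gamma(z):=\exp(-\pi\|z\|^2)$, we put
$$
u_\lambda(v):=\psi(v)\,e(-\lambda w(v)),\qquad
\tilde u_\lambda(v):=\lambda^{m/2}\int_{\Pi_+}\psi(y)\,
\gamma\big(\sqrt\lambda(v-y)\big)\,e(-\lambda P_y(v))\,dy .
$$
We substitute $y=v-z/\sqrt\lambda$ and use $\int\gamma=1$ and Minkowski's
inequality. This bounds $\|\tilde u_\lambda-u_\lambda\|_2$ by
$$
\int\gamma(z)\Big(\big\|\psi(\cdot+z/\sqrt\lambda)-\psi\big\|_2
+\big\|\psi(y)\big(e(\lambda(w-P_y)(y+z/\sqrt\lambda))-1\big)\big\|_{L^2(dy)}\Big)\,dz .
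$$
For $y\in\Pi_+$ and fixed $z$, we have
$\lambda(w-P_y)(y+z/\sqrt\lambda)\to0$. By dominated convergence, it follows
that $\|\tilde u_\lambda-u_\lambda\|_2\to0$. In (\ref{weak}) we may thus
replace $T_\lambda\psi(\eta)=\lambda^{m/2}\widehat{u_\lambda}(\lambda\eta)$ by
$$
\lambda^{m/2}\,\widehat{\tilde u_\lambda}(\lambda\eta)
=\lambda^{m/2}\int_{\Pi_+}\psi(y)\,e\big(\lambda(\ip\eta y-w(y))\big)\,
G_y\big(\sqrt\lambda(\eta-\nabla w(y))\big)\,dy ,
$$
where $G_y$ is the Fourier transform of
$z\mapsto\gamma(z)\,e(-\frac12\ip{A_yz}z)$. As $A_y$ is bounded, the functions
$G_y$ with $\psi(y)\ne0$ have a common integrable majorant. Substituting
$\eta=\nabla w(y)+\zeta/\sqrt\lambda$, we find that the integral on the
left-hand side of (\ref{weak}) is, up to $o(1)$,
$$
\int_{\Pi_+}\psi(y)\int G_y(\zeta)\,b(\eta)\,
e\big(-\lambda(H(\eta)-\ip\eta y+w(y))\big)\,d\zeta\,dy .
$$
We have $H(\nabla w(y))=\ip{\nabla w(y)}y-w(y)$. Hence, by (F1),
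$$
\lambda\big(H(\eta)-\ip\eta y+w(y)\big)\to\tfrac12\ip{A_y^{-1}\zeta}\zeta
$$
for fixed $y$ and $\zeta$. By dominated convergence, the double integral tends
to
$$
\int_{\Pi_+}\psi(y)\,b(\nabla w(y))\int G_y(\zeta)\,
e\big(-\tfrac12\ip{A_y^{-1}\zeta}\zeta\big)\,d\zeta\,dy .
$$
Finally, the Fourier transform of $e(-\frac12\ip{A_y^{-1}\zeta}\zeta)$, as a
tempered distribution, is the function
$e(-m/8)(\det A_y)^{1/2}e(\frac12\ip{A_yz}z)$. So the inner integral equals
$$
e(-m/8)\,(\det A_y)^{1/2}\int\gamma(z)\,dz=e(-m/8)\,(\det A_y)^{1/2},
$$
which proves (\ref{weak}). \proofbox

\end{document}
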